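# A Nearly Tight Algorithm for Edge Coloring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kowalik and Socała proved that list edge coloring of $n$-vertex simple graphs cannot be solved in time $2^{o(n^2)}$ unless the Exponential Time Hypothesis (ETH) fails. It has remained open whether their theorem holds without lists. For ordinary edge coloring, the known bounds were $2^{O(n^2)}$ and, under ETH, $2^{\Omega(n)}$.

We settle this question. An optimal edge coloring of a simple graph can be found deterministically in time $2^{n\log^{O(1)}n}$ and polynomial space. Under ETH this is optimal up to the polylogarithmic factor in the exponent, and the list version is strictly harder than the ordinary one.

## 1 Introduction

A *$k$-edge-coloring* of a graph assigns one of $k$ colors to each edge so that edges with a common endpoint get different colors. The problem Edge Coloring asks whether a given simple graph has such a coloring. It is NP-complete [10]. For a graph with $n$ vertices and $m$ edges it can be solved in time $2^mn^{O(1)}$ [3, 4], and Akmal and Koana [1] improved this to $2^{m-3n/5}n^{O(1)}$. In the worst case these bounds are $2^{\Theta(n^2)}$, whereas Holyer's reduction [10] and the Sparsification Lemma [11] exclude only time $2^{o(n)}$ under ETH.

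In List Edge Coloring, each edge must take its color from its own list. Here Kowalik and Socała [13] closed the gap, by showing that time $2^{o(n^2)}$ is impossible under ETH. They left open whether the same holds for Edge Coloring. Kulikov and Mihajlin [15] found a barrier to deriving such a bound from the Strong ETH. Recently Chen, Folz and Shan [6] gave a polynomial algorithm for graphs of maximum degree at least about $n/4$. To our knowledge, no $2^{o(n^2)}$-time algorithm for all graphs was known. We prove the following.

**Theorem 1.** *There is a deterministic algorithm that solves Edge Coloring on $n$-vertex simple graphs, and finds a coloring if one exists, in time $2^{n\log^{O(1)}n}$ and polynomial space.*

Together with the two lower bounds above, this separates the two problems.

**Corollary 2.** *Assume ETH. The infimum of all $\alpha$ for which there is a $2^{O(n^\alpha)}$-time algorithm is $1$ for Edge Coloring and $2$ for List Edge Coloring. In particular, for no $\delta>0$ does the list version reduce, in time $2^{o(n^2)}$, to Edge Coloring on $O(n^{2-\delta})$ vertices.*

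The algorithm replaces each dense expanding part of the graph by a *hub*, which imposes just one linear condition on each color (Section 5). A sparse graph remains, and we show that the colors of a near-linear number of its edges determine whether these conditions can be met (Section 4). Both steps exchange colors along Kempe chains, which lists would forbid.

The closest earlier argument is that of Chen, Folz and Shan [6]. They also color the edges outside a few dense parts, balance the missing colors, and extend inwards. Their parts are boundedly many and have almost complete palettes; ours have neither property. Ferber and Jain [7] edge-colored regular spectral expanders, and hubs resemble Hilton's amalgamations [9]. We use the absorbing method [19], with a template as in [17] and a routing network in the spirit of [14]. Finding disjoint paths in expanders by hypergraph matching theorems is a known technique [5, 18], and we extract expanders by maximizing a density, as in [20].

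## 2 Preliminaries

We assume that $n$ is large. Let $L$ be the power of two with $2\log_2n\le L<4\log_2n$, and put
$$\gamma=L^{-9},\qquad \varepsilon=\gamma^5,\qquad g=\varepsilon^{-3},\qquad \tau=\varepsilon^{-9},\qquad s=\varepsilon^{-31}.$$
All implied constants are absolute, and $\tilde O$ hides powers of $L$. *With high probability* (w.h.p.) means with probability $1-n^{-\omega(1)}$. Union bounds over polynomially many events are left implicit. Randomness occurs only in existence proofs. We write $\lambda_i$ for the $i$-th largest eigenvalue and $\|\cdot\|$ for the spectral norm.

**Tools.** We use Chernoff bounds, including the following sequential form. If variables in $[0,b]$ have conditional expectations summing to at most $\mu$, then their sum exceeds $2\mu$ with probability at most $e^{-\mu/3b}$. We also need four published results.

**Theorem 3** (Tropp [21]). *Let $X_j$ be symmetric $d\times d$ martingale differences with $X_j^2\preceq M_j^2$ for fixed symmetric $M_j$, and let $\nu^2\ge\|\sum M_j^2\|$. Then $\Pr[\|\sum X_j\|>t\nu]\le 2de^{-t^2/8}$.*

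**Theorem 4** (Karger and Stein [12]). *For every integer $\alpha\ge1$, a connected weighted graph on $d$ vertices has at most $d^{2\alpha}$ cuts of weight at most $\alpha$ times the minimum.*

**Theorem 5** (Lev, Muzychuk and Pinchasi [16]). *Let $Z$ be a nontrivial finite abelian group of exponent $m$. Given more than $2m\ln\log_2|Z|$ generating sets of $Z$, every element of $Z$ is a subset sum of their multiset union.*

**Theorem 6** (Haxell [8]). *Let $\mathcal P_1,\dots,\mathcal P_d$ be families of sets of size at most $r$. Suppose that for each nonempty $J\subseteq\{1,\dots,d\}$, no set of at most $(2r-1)(|J|-1)$ elements meets all members of $\bigcup_{j\in J}\mathcal P_j$. Then one can choose pairwise disjoint sets, one from each family.*

**Concentrated sets.** Let $X$ be a random vertex set and $q(v)=\Pr[v\in X]$. We call $X$ *concentrated* if, for all fixed symmetric $d\times d$ matrices $M_v$, all $\nu^2\ge\|\sum M_v^2\|$ and all $t>0$,
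$$\Pr\Big[\Big\|\sum_v(\mathbf 1_X(v)-q(v))M_v\Big\|>t\nu\Big]\le O(d)\,e^{-\Omega(t^2)}.$$
By Theorem 3, a set whose elements are chosen independently is concentrated. Complements of concentrated sets are concentrated. So are intersections of two or three independent ones, because
$$\mathbf 1_X\mathbf 1_{X'}-qq'=(\mathbf 1_X-q)\mathbf 1_{X'}+q(\mathbf 1_{X'}-q').$$

## 3 Balanced Colorings

A *stub graph* is a simple graph together with *stubs*, which are edges with only one endpoint. Edges and stubs are called *items*. Each stub belongs to one of $N$ *hubs*, and a stub of hub $h$ has *label* $e_h$ or $-e_h$ in $\mathbb Z^N$.

A *$k$-coloring* gives distinct colors to the items at each vertex. The *load* $\ell_c$ of a color $c$ is the sum of the labels of its stubs. The coloring is *balanced* if all loads are zero. The stub graph is *full* if each vertex has exactly $k$ items. Where stated, we also allow *parity hubs*, whose coordinate is taken modulo 2.

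The items of two colors $a,b$ form vertex-disjoint *chains*. These are even cycles and paths, and a path may end in stubs. The *charge* of a stub is its label if it has color $a$, and minus its label if it has color $b$. *Flipping* a chain exchanges $a$ and $b$ on it. This subtracts its total charge from $\ell_a$ and adds it to $\ell_b$.

**Lemma 7 (Mixing).** *Consider a balanced coloring, with parity hubs allowed, and a set $C$ of $g$ colors. There is a random procedure that inspects only the items colored from $C$, redistributes these colors among them, and keeps the coloring balanced, with the following property.*

*Let $\Sigma$ be any set of stubs of one hub, let $c\in C$, and let $X$ be the set of vertices that end up with a stub of $\Sigma$ colored $c$. Then $X$ is concentrated, $g\Pr[v\in X]$ is the number of stubs of $\Sigma$ at $v$ colored from $C$, and for every $u$,*
$$\sum_v|\operatorname{Cov}(\mathbf 1_X(u),\mathbf 1_X(v))|\le2.$$

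*Proof.* The chains of two colors have total charge zero. Partition them into minimal nonempty sets of charge zero, called *circuits*.

A circuit has at most four stubs of each hub. To see this, pair its stubs within each hub so that paired charges cancel, and glue the chains along the pairs. Each resulting component has charge zero, so there is a single path or cycle. Traverse it. If three pairs belonged to one hub, two of them would be entered through stubs of equal charge. The stretch between those two would have charge zero, contradicting minimality.

Identify $C$ with $\{0,1\}^r$. In round $i=1,\dots,r$, take all pairs of colors differing exactly in coordinate $i$, and flip each of their circuits independently with probability $1/2$.

Let $z_a$ be the indicator vector of the vertices with a stub of $\Sigma$ colored $a$. After round $i$, consider the average of $z_a$ over the $j=2^{r-i}$ colors that agree with $c$ in the first $i$ coordinates. It starts at the stated marginals and ends at $\mathbf 1_X$. Round $i$ changes it by $\frac1{2j}\sum\pm y$, with independent uniform signs. Here the sum runs over the circuits of $j$ pairs $\{a,b\}$, and $y$ is the contribution of a circuit to $z_a-z_b$.

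Each $y$ is a $\{0,\pm1\}$-vector with at most four nonzero entries. Within one pair of colors the supports are disjoint. Hence the covariances in a row have absolute sum at most $\sum_j 4j/(2j)^2\le2$.

Moreover, $(\sum_vy_vM_v)^2\preceq4\sum_{y_v\ne0}M_v^2$. By Theorem 3, the round changes the matrix sum by more than $t\nu j^{-1/4}$ with probability at most $2de^{-t^2\sqrt j/8}$. Summing over $j=1,2,4,\dots$ proves concentration. ∎

**Lemma 8 (Transfer).** *Consider any coloring of a full stub graph. Suppose $\ell_a,\ell_b,z\in2\mathbb Z^N$ and $z$ lies on the segment between $\ell_a$ and $\ell_b$. Then flipping some chains of the colors $a,b$ makes the load of $a$ equal to $z$.*

*Proof.* Put $\delta=\ell_a-\ell_b$ and write $\ell_a-z=t\delta$ with $t\in[0,1]$. Every path chain has two stubs, so we may view it as an edge between two hubs. All degrees in this multigraph are even. Fix an Eulerian orientation.

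For a chain with charge $x$, oriented from $h$ to $h'$, put $y=e_h-e_{h'}$ and form the column $\frac12(y+x,\,y-x)\in\mathbb Z^{2N}$. Its tail contributes a single $+1$ and its head a single $-1$. These columns therefore form a totally unimodular matrix.

The columns sum to $\frac12(\delta,-\delta)$. Since $\frac t2(\delta,-\delta)$ is integral, it is the sum of a subset of them. The corresponding chains have total charge $t\delta$, and we flip them. ∎

## 4 Balanced Coloring in Sparse Graphs

In this section we prove the following lemma.

**Lemma 9.** *Let $s^2\le k\le n$ and $g\mid k$. Consider a stub graph with $n$ vertices and $N\le n^2$ hubs, in which every subgraph has average degree at most $2k/L^3$, not counting stubs. One can decide whether it has a balanced $k$-coloring in time $2^{\tilde O(n+Nk)}$ and polynomial space.*

### 4.1 Intuition

We guess the colors on the small cuts between hubs. Everything else is well connected, so we can color it from scratch while planting many chains that may be flipped independently. These flips put the loads into prescribed congruence classes. Lemma 8 then turns the congruences into exact balance.

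### 4.2 Construction

Reject if a vertex has more than $k$ items or if the labels do not sum to zero. Take two disjoint copies of the input, with separate hubs. Complete every vertex to $k$ items using stubs of one new hub, positive in the first copy and negative in the second. This gives an equivalent full stub graph.

Next, guess $g$ disjoint color classes, each of load zero and covering every vertex once. We call these colors *spare*. Deleting their items leaves a full stub graph $I$. From now on $k$ and $N$ refer to $I$. Its subgraphs have average degree at most $D=3k/L^3$.

Initially all items of $I$ are *ordinary* and all vertices are *open*. The *cover* is a graph with nodes $\pm v$ for each vertex $v$ and *hub nodes* $\pm e_h$ for each hub $h$. An ordinary edge $uv$ gives the links $\{u,-v\}$ and $\{-u,v\}$. An ordinary stub at $v$ with label $x$ gives the links $\{v,x\}$ and $\{-v,-x\}$.

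We apply two rules for as long as possible, updating the cover. They turn ordinary items into *special* ones.

1. If two hub nodes in one component can be separated by deleting fewer than $L^8k$ links, make the corresponding items special.
2. If an open vertex has more than $k/L^2$ special items, *close* it and make all its items special.

**Claim 1.** *There are $O(L^{10}Nk)$ special items.*

*Proof.* Rule 1 is applied at most $2N$ times, so it creates a set $S_0$ of at most $2L^8Nk$ special items. Let $Z$ be the set of closed vertices. When a vertex is closed, each special item it already has lies in $S_0$ or leads to a vertex closed earlier. Hence $|Z|k/L^2\le2|S_0|+D|Z|$, which gives $k|Z|=O(L^2|S_0|)$. ∎

For each pair $\{\Gamma,-\Gamma\}$ of components of the final cover, create a new hub. It is a parity hub if $\Gamma=-\Gamma$. Let $\pi$ map the nodes of $\Gamma$ to the unit vector of this hub, and those of $-\Gamma$ to its negative. Extend $\pi$ linearly from the hub nodes to $\mathbb Z^N$. The lattice $\Lambda=\ker\pi$ is generated by the differences of hub nodes lying in a common component.

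Define a stub graph $I'$ with the new hubs as follows. Apply $\pi$ to all labels, and cut each ordinary edge $uv$ into two stubs with labels $\pi(u)$ and $\pi(v)=-\pi(u)$. All ordinary items at a vertex $v$ now have the same label $\pi(v)$. Thus a proper coloring of the special items determines the loads in $I'$. Call it *feasible* if they are all zero. A coloring of $I$ restricts to a feasible coloring exactly when all its loads lie in $\Lambda$.

The algorithm accepts if, for some choice of spare classes, there is a feasible coloring. By Claim 1, exhaustive search stays within the required time and space.

### 4.3 Structure of coloring

Write $k=\sum_{i=0}^rd_i2^i$ with $d_i\in\{1,2\}$. Split the colors into blocks $B_i$ of size $d_i2^i$, and let $P_i=B_0\cup\dots\cup B_{i-1}$. Form a binary tree with root $P_{r+1}$. For $1\le i\le r$, the node $P_{i+1}$ has left child $P_i$ and right child $B_i$. Each block is then halved repeatedly, down to single colors.

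Give $P_i$ the *modulus* $m(P_i)=2^{i+2}$, and give every other node $B$ the modulus $m(B)=2|B|$. Write $\ell(B)=\sum_{c\in B}\ell_c$. Our goal is the following.

**Claim 2.** *If there is a feasible coloring, then $I$ has a $k$-coloring with $\ell(B)\in m(B)\Lambda$ for every node $B$ of the tree.*

*Proof.* We proceed in five steps.

**Step 1: routes.** Repeatedly remove all vertices of degree at most $2D$. This gives at most $L$ *levels*, the first being lowest. Each vertex has at most $2D$ neighbors on its own or higher levels.

An open vertex therefore has at least $k/2$ ordinary items that are stubs or lead to a lower level. A *descent* follows a uniformly random such item at each step, until it takes a stub.

A *route* is a path of ordinary edges, possibly a single vertex, with two distinct ordinary stubs at its ends. It has two lifts to the cover, each joining two hub nodes $x,x'$. If it is colored alternately with two colors, its charge is $\pm(x-x')$.

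Extend each ordinary item by independent descents from its endpoints. A step takes a prescribed item, or reaches a prescribed vertex, with probability at most $2/k$. So the outcome is a route with probability $1-O(L^2/k)$, and it has at most $2L$ vertices. Let the *weight* $w(R)$ be the expected number of items whose outcome is the route $R$. We consider only routes of positive weight.

Let $\phi$ be the largest expected number of descents visiting one vertex. Then $\phi\le k+2D\cdot2\phi/k$, so $\phi\le2k$. Hence the routes through a vertex weigh at most $2k$ in total, and those through an item weigh at most $5$.

A *cut* is a nontrivial bipartition $Y$ of the hub nodes of one component. Let $\mu(Y)$ be the weight of the routes having a lift whose ends are separated by $Y$. Put every other node of the component on a side where its lifted descent ends with probability at least $1/2$. Since Rule 1 does not apply, at least $L^8k/2$ items have a link between the sides. Each of them produces a route counted by $\mu(Y)$ with probability at least $1/4-o(1)$. Thus $\mu(Y)\ge L^8k/10$.

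In the weighted graph whose edges are the lifts, $Y$ has weight between $\mu(Y)$ and $2\mu(Y)$. Theorem 4 now gives
$$\sum_Y\exp\Big(-\frac{\mu(Y)}{2L^6k}\Big)=n^{-\omega(1)}.\tag{1}$$

**Step 2: the special items.** Start from a balanced coloring of $I'$. Partition the colors into groups of size $g$ so that each open vertex has at most $2g/L^2$ special items in each group. A random partition does this. Apply Lemma 7 to each group and keep the resulting feasible coloring.

Let $T_a$ be the set of open vertices with a special item of color $a$. Within any one component of the cover, $T_a$ is concentrated, with marginals at most $2/L^2$.

**Step 3: planting.** For each inner node of the tree, whose left child has modulus $m$, create $mL^2$ *tasks*. A task is a pair of colors, one from each child; repetitions are allowed. Each child has at least $m/8$ colors. Spreading the tasks evenly puts each color in $O(L^3)$, hence at most $L^4$, tasks overall.

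Make each pair (task, route $R$) a *candidate* independently with probability $w(R)/(L^6k)$. Two such pairs *conflict* if their routes share an item, or if their routes share a vertex and their tasks share a color.

Scan all pairs in a fixed order. A pair with task $\{a,b\}$ is *obstructed* if its route meets $T_a\cup T_b$ or it conflicts with an earlier candidate. *Plant* every unobstructed candidate by coloring its route alternately $a,b$. The partial coloring stays proper.

Fix a task $\{a,b\}$ and a cut $Y$. Put $\mu=\mu(Y)$, and consider only the routes counted by $\mu$. There are two kinds of obstruction.

- Let $\mu_v$ be the weight of these routes through $v$. Then $\mu_v\le2k$ and $\sum\mu_v\le2L\mu$. By concentration, those meeting $T_a\cup T_b$ weigh at most $\mu/4$, except with probability $O(e^{-\Omega(\mu/Lk)})$.
- A fixed pair conflicts with $O(1/L)$ candidates in expectation, and one candidate obstructs weight at most $4Lk$. So conflicts obstruct weight at most $\mu/4$, except with probability $e^{-\Omega(\mu/Lk)}$.

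The probability that weight at least $\mu/2$ is unobstructed when scanned, and yet none of it is planted, is at most $e^{-\mu/(2L^6k)}$. By (1), w.h.p. every task has a planted route across every cut. Hence *the charges of the routes planted for any one task generate $\Lambda$.*

In expectation, $O(k/L^2)$ candidates pass through a given vertex. The candidates involving a given color visit $O(k/L^2)$ vertices of a given neighborhood in expectation, and each visits at most $2L$. Together with Step 2, this shows that w.h.p. every open vertex $u$ has $o(k)$ colored items, and every color is present at only $o(k)$ of the vertices joined to $u$ by ordinary edges. Fix an outcome with all these properties.

**Step 4: extension.** Process the open vertices from the highest level to the lowest, coloring all remaining items at each. A vertex receives at most $2D$ new colors before it is processed.

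Suppose that when we reach $u$, each color is present at only $o(k)$ of its unprocessed ordinary neighbors. Join each uncolored item at $u$ to the colors missing at all its endpoints. On the colors missing at $u$, this is a bipartite graph with equal sides of size at most $k$ and minimum degree $(1-o(1))k$. By Hall's theorem it has at least $k/3$ disjoint perfect matchings. Use a uniformly random one of them.

To justify the supposition, fix $u$ and a color $a$. There are at most $2Dk$ edges through which a neighbor of $u$ can receive $a$ before being processed. Each gets $a$ with conditional probability at most $3/k$, and each step gives $a$ to at most one of them. So w.h.p. at most $12D=o(k)$ of them get $a$, and the process succeeds.

**Step 5: congruences.** We now have a coloring of $I$ with all loads in $\Lambda$. Its planted routes are chains that can be flipped independently. The root has load zero, and we go down the tree.

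Consider an inner node whose left child $B$ has modulus $m$. Its $mL^2$ tasks supply that many generating sets of $\Lambda/m\Lambda$. By Theorem 5, flipping some of their routes gives $\ell(B)\in m\Lambda$. These flips do not change the load of the node or of its ancestors, nor any color outside it. The modulus of the right child divides those of its parent and its sibling, so its congruence follows. ∎

### 4.4 Equivalence

If the input has a balanced coloring, the algorithm clearly accepts. Conversely, suppose it accepts. Take the coloring from Claim 2 and put back the spare colors. We make all loads zero using Lemma 8.

First we equalize each block, from the leaves upward. Suppose the loads are constant on each half of a node $B$. Both values, and their average $\ell(B)/|B|$, are even vectors. So we can pair the colors of the two halves and average each pair.

Now put $y_i=\ell(P_i)/2^{i+1}$ and $z_i=\ell(B_i)/2^{i+1}$. Then
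$$y_0=y_{r+1}=0,\qquad y_{i+1}=(y_i+z_i)/2.$$
The $y_i$ are even, and hence so are the $z_i$. Each color of $B_i$ has load $z_i$ or $2z_i$. Thus $B_i$ holds $2^{i+1}$ portions $z_i$, and any portion can be moved to a color of load zero.

Assign two spare colors, initially *empty*, to each of the stages $1,\dots,r+1$. We define recursively how to *deliver* $y_i$ to a color of load zero. For $y_0$ there is nothing to do. To deliver $y_{i+1}$:

1. If both colors of stage $i+1$ are empty, deliver $y_i$ to one, move a portion $z_i$ to the other, and average them. Both now hold $y_{i+1}$.
2. Exchange a nonempty color of stage $i+1$ with the recipient, and mark it empty.

Deliver $y_{r+1}=0$ exactly $2^{r+2}$ times to one further spare color. This causes exactly $2^{i+1}$ deliveries of $y_i$ and consumes exactly $2^{i+1}$ portions $z_i$. All blocks and stages end up empty, so the coloring is balanced. This proves Lemma 9.

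## 5 Edge Coloring in Simple Graphs

Until Section 5.6, the graph $G$ has maximum degree at most $k$, where $s^3\le k\le n$ and $g\mid k$. We define *certificates* of $\tilde O(n)$ bits and prove the following.

**Lemma 10.** *$G$ is $k$-edge-colorable if and only if it has a certificate.*

### 5.1 Intuition

A color class covers equally many vertices on the two sides of any bipartite subgraph. We replace each dense bipartite expander by a hub that remembers only this condition. Given a balanced coloring, we turn the stubs back into matchings, a few colors at a time, until a subgraph of polylogarithmic degree is left. An *absorber*, built from $s$ reserved colors, takes whatever that subgraph is. A few edges may have endpoints with too few reserved colors in common. We keep those out of the hubs.

### 5.2 Construction

While the remaining graph has a subgraph of average degree above $k/L^3$, choose disjoint vertex sets $V^+,V^-$ maximizing
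$$e(V^+,V^-)\big/|V^+\cup V^-|^{1+1/L},$$
and remove the edges between them. This takes time $2^{O(n)}$ and yields edge-disjoint bipartite graphs $H_1,\dots,H_N$.

**Claim 3.** *Each $H=H_h$ has minimum degree at least $\gamma k$, and its normalized adjacency matrix has $\lambda_2\le1-\gamma$.*

*Proof.* Every graph has a bipartite subgraph with at least half its edges, and $n^{1/L}\le2$. So $e(H)\ge|V(H)|k/(8L^3)$. Let $T$ contain a fraction $x\le1/2$ of $V(H)$. By maximality, the number of edges of $H$ leaving $T$ is at least
$$e(H)\big(1-x^{1+1/L}-(1-x)^{1+1/L}\big)\ge\frac{e(H)\,x}{2L}\ge\frac{|T|k}{16L^4}.$$
Apply this to singletons, and use Cheeger's inequality. ∎

Each vertex thus lies in at most $1/\gamma$ of the graphs $H_h$. Since $G$ is simple, each $H_h$ has at least $(\gamma k)^2$ edges, so $Nk\le n/\gamma^2$. For $v\in V(H_h)$, let $\sigma_h(v)=\pm1$ be its side and let $p_h(v)=\deg_{H_h}(v)/k\in[\gamma,1]$.

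A *certificate* consists of edge sets $S,A\subseteq E(G)$ of maximum degree at most $s$, and integers $f_h(v)=(1\pm\varepsilon)\tau p_h(v)$ for $v\in V(H_h)$. With $Q_h=H_h-(S\cup A)$, it must satisfy two conditions.

- **(a)** For all subgraphs $F_h\subseteq Q_h$ with degrees $f_h$, the graph $A\cup F_1\cup\dots\cup F_N$ is $s$-edge-colorable.
- **(b)** Delete from $G$ the edges of $A$ and of every $Q_h$. For each $h$ and $v\in V(H_h)$, attach to $v$ exactly $\deg_{Q_h}(v)-f_h(v)$ stubs with label $\sigma_h(v)e_h$. This stub graph has a balanced $(k-s)$-coloring.

### 5.3 Matchings in an expander

We fix $H=H_h$ and drop the index. For a spanning subgraph $Q\subseteq H$, let $K(Q,t)$ be the symmetric matrix with entry $1/(t\sqrt{p(u)p(v)})$ for $uv\in Q$, and zero elsewhere. Call $(Q,t)$ *good* if
$$t\ge\tau,\qquad \deg_Q=(1\pm\varepsilon)tp,\qquad \lambda_2(K(Q,t))\le1-\gamma/2.$$
By Claim 3, $(H,k)$ is good.

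**Claim 4.** *Let $(Q,t)$ be good and $\varepsilon\le\theta\le1$. Let $X$ be concentrated, with marginals $(1\pm O(\varepsilon))\theta p$. Give each edge $uv$ of $Q$ the weight $y_{uv}=1/(\theta tp(u)p(v))$. Then w.h.p. every vertex of $H$ sends weight $1\pm O(\varepsilon)$ to $X$, and the following holds.*

*Let $Q'$ arise from $Q[X]$ by deleting vertices and edges so that each remaining vertex loses weight at most $\delta$, where $\varepsilon\le\delta=o(\gamma)$. Then the weighted Laplacian of $Q'$ has spectral gap at least $\gamma/4$. If the sides of $Q'$ have equal size, there is a random perfect matching of $Q'$ containing each edge $uv$ with probability $(1\pm O(\delta/\gamma))y_{uv}$.*

*Proof.* The first assertion is scalar concentration. Let $K=K(Q,t)$ and $W=\operatorname{diag}(\mathbf 1_X/(\theta p))$. The weighted adjacency matrix of $Q[X]$, padded with zeros, is $Y=W^{1/2}KW^{1/2}$. We have $\|W\|\le\varepsilon^{-2}$. Also $\|K\|\le1+\varepsilon$, because $K\sqrt p=(1\pm\varepsilon)\sqrt p$.

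The matrices $M_v=Ke_ve_v^{\mathsf T}K/(\theta p(v))$ are positive semidefinite. Each has norm $O(1/(t\theta\gamma^2))$, and their sum has norm $O(1/(\theta\gamma))$. Hence $\|\sum M_v^2\|=O(\varepsilon^7/\gamma^3)$, and w.h.p.
$$KWK\preceq(1+O(\varepsilon))K^2+\varepsilon^3I.$$
The matrices $W^{1/2}K^2W^{1/2}$ and $KWK$ have the same spectrum, and bipartite spectra are symmetric. Using the last inequality twice gives
$$\lambda_2(Y)^2=\lambda_3(Y^2)\le\lambda_3(KWK)+O(\varepsilon)\le\lambda_2(K)^2+O(\varepsilon).$$
So $\lambda_2(Y)\le1-\gamma/3$. The deletions raise $\lambda_2$ by at most $\delta$ and leave weighted degrees $1\pm O(\delta)$. This gives the spectral gap.

Consequently, every set $T$ of at most half the vertices of $Q'$ has outgoing weight at least $\gamma|T|/8$. If the sides are equal, the degree errors, signed by side, sum to zero, and their sum over $T$ is $O(\delta|T|)$. By the max-flow min-cut theorem, they can be corrected by changing each $y_{uv}$ by $O(\delta/\gamma)y_{uv}$. The result is a fractional perfect matching of a bipartite graph, hence a convex combination of perfect matchings. ∎

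**Claim 5.** *Let $Q$ be $H$ minus a graph of maximum degree at most $2s$, and let $f=(1\pm\varepsilon)\tau p$. Consider a stub graph containing no edge of $Q$, in which hub $h$ has $\deg_Q(v)-f(v)$ stubs of sign $\sigma(v)$ at each $v\in V(H)$. Suppose it has a balanced $(k-s)$-coloring. Then for some $F\subseteq Q$ with degrees $f$, it still has one after these stubs are replaced by the edges of $Q-F$.*

*Proof.* Partition the colors into groups of size $g$ so that each $v$ has $(1\pm\varepsilon)gp(v)$ stubs of $h$ in each group. A random partition does this.

We treat the groups in turn, replacing the stubs of each color by a matching on the same vertices. This preserves properness and balance. Let $Q^j$ be the unused part of $Q$ after $j$ groups, and put $t_j=\tau+k-s-jg$ and $K_j=K(Q^j,t_j)$. Automatically $\deg_{Q^j}=(1\pm\varepsilon)t_jp$. Also $\|K_0-K(H,k)\|=o(\gamma)$.

Suppose $(Q^j,t_j)$ is good. Apply Lemma 7 to the next group, with fresh randomness. For each of its colors $c$, the vertices with a stub of $h$ colored $c$ form a set $X_c$ with equal sides. W.h.p. Claim 4 holds for all these sets, with $\theta=1$. Choose their random perfect matchings one after another, each avoiding the previous ones. This costs weight at most $g/(\tau\gamma^2)\le\varepsilon$ per vertex. Let $M$ be the union of the matchings.

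Identify graphs with their adjacency matrices, and condition on the previous groups. Given $X_c$ and the earlier choices, the expected matching of color $c$ differs from the weighted matrix of $Q^j[X_c]$ by $O(\varepsilon/\gamma)$ in the $\ell_1$-norm of each row. By the marginals and covariances in Lemma 7, the expectation of the latter matrix differs from $Q^j/t_j$ by $O(\varepsilon)$ in each row. Thus
$$\|\mathbb EM-gQ^j/t_j\|=O(g\varepsilon/\gamma).$$

With $P=\operatorname{diag}(p)$, we have
$$K_{j+1}-K_j=t_{j+1}^{-1}\,P^{-1/2}\big(gQ^j/t_j-M\big)P^{-1/2}.$$
Stop the process if goodness or Claim 4 fails. The conditional expectations of the increments have total norm $O(L\varepsilon/\gamma^2)=o(\gamma)$. The $j$-th increment has norm $O(g/(\gamma t_{j+1}))$, and the squares of these bounds sum to $O(g/(\gamma^2\tau))$. By Theorem 3, w.h.p. $\|K_j-K_0\|=o(\gamma)$ throughout. So w.h.p. the process never stops early, and its unused edges form $F$. ∎

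### 5.4 The absorber

**Claim 6.** *Let $Q$ be $H$ minus a graph of maximum degree at most $s$. Let $V_1,\dots,V_s\subseteq V(H)$ be independent concentrated sets, each with equal sides and marginals $(1\pm O(\varepsilon))p$. Then w.h.p. the following implication holds.*

*If every edge of $Q$ lies inside at least $\gamma^2s/16$ of the sets, then there are $A\subseteq Q$ and $f=(1\pm\varepsilon)\tau p$ such that:*

- *$\deg_A(v)+f(v)=|\{c:v\in V_c\}|$ for every $v$;*
- *for every $F\subseteq Q-A$ with degrees $f$, the graph $A\cup F$ has an edge coloring in which each color $c$ covers exactly $V_c$.*

*Proof.* Let $U$ contain each $v$ independently with probability $\varepsilon/p(v)$. W.h.p. the following hold, and we fix such an outcome.

- Claim 4 holds in $(H,k)$ for every $V_c$ with $\theta=1$, and for every $U\cap V_a\cap V_b$ with $a\neq b$ and $\theta=\varepsilon$.
- Every vertex has at most $2\varepsilon k/\gamma$ neighbors in $U$.
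- Every $V_a\cap V_b\cap V_c$ contains at least a $\gamma^3/2$ fraction of each neighborhood and of the positive side.

A *slot* is a pair $(v,c)$ with $v\in V_c$. We must cover each slot exactly once.

A *wire* of *type* $\{a,b\}$, with $a<b$, is a path to be colored alternately $a,b$, in either of the two ways. Its ends are *toggles*. A toggle at $v$ covers one of $(v,a)$ and $(v,b)$. Its *value* is 1 if it covers $a$ at a positive vertex or $b$ at a negative vertex, and 0 otherwise. Since $H$ is bipartite, the two colorings of a wire give its toggles the values $(0,1)$ and $(1,0)$. We first design and place the toggles, and then find the wires.

**Ports.** Let $F_0$ contain each edge of $Q$ independently with probability $\tau/k$. Fix an outcome with $f:=\deg_{F_0}=(1\pm\varepsilon)\tau p$.

Make each slot a *port* independently with probability $\rho=\varepsilon^6$. Assign each port of $v$ to one of $f(v)$ *classes*, uniformly at random. For $uv\in Q$, a class of $u$ and a class of $v$ share $\Omega(\gamma^2s\rho^2/\tau^2)=\Omega(\gamma^{-3})$ colors in expectation. So w.h.p. all such pairs of classes share a color, and all classes have at least two ports.

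Order each class randomly, and create a *class toggle* for every two consecutive ports. For any one port of the class, these toggles can be set to cover exactly the other ports.

Now let $F\subseteq Q$ have degrees $f$. Match the edges of $F$ at each vertex to its classes. Give each edge a color common to its two classes, and set the class toggles to cover the remaining ports. The setting obtained from $F_0$ is the *default*.

By symmetry, a vertex has a class toggle of a given type with probability $O(\rho/(\gamma^2s))$, independently of other vertices. Hence w.h.p. each type has at most
$$m=\lceil\rho|V(H)|/(\gamma^3s)\rceil\ge s$$
class toggles, and at most $\rho k/(\gamma^3s)$ in any neighborhood. Fix such ports and classes.

**Rotors.** For each ordered triple $(a,b,c)$ of distinct colors, create $\lceil m/s\rceil$ *rotors*. A rotor is a positive vertex with toggles of types $\{a,b\},\{b,c\},\{c,a\}$. By default these cover $a,b,c$ respectively. When the rotor is *turned*, they cover $b,c,a$.

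Given $F$, let $\psi(a,b)$ be the sum of $\sigma(v)$ over the class toggles that moved from $a$ to $b$ relative to the default, minus the same sum for moves from $b$ to $a$. Both $F$ and $F_0$ cover equally many ports of each color on the two sides. So $\psi$ is a circulation on the colors, with entries bounded by $m$.

By flow integrality, $-\psi=\sum_{c=1}^s\psi_c$ for integer circulations $\psi_c$ with entries bounded by $\lceil m/s\rceil$. Whenever $\psi_c(a,b)>0$ and $c\notin\{a,b\}$, turn that many rotors $(a,b,c)$. For fixed $c$, these directed triangles sum to $\psi_c$: the difference is a circulation supported on a star, and hence zero.

So we can turn rotors in such a way that, *for each type, the total value of the class and rotor toggles equals its default.*

**Junctions.** A *junction* of type $\{a,b\}$ uses a third color $c$. It consists of a path $v_0uv_1$ with $u$ positive, an $\{a,c\}$-wire from $v_0$ to $v_1$, and an $\{a,b\}$-toggle at each of $u,v_0,v_1$. The path and the wire form an even cycle. The nine slots at $u,v_0,v_1$ can be covered in the following three ways.

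- All three toggles cover $b$, and the cycle alternates $a,c$.
- For $j=0$ or $j=1$, the edge $uv_j$ has color $b$. The toggles at $u$ and $v_j$ cover $a$, and the third toggle covers $b$. The rest of the cycle alternates $c,a,\dots,c$.

These realize the three patterns in which exactly one toggle has value 0. Exchanging the roles of $a$ and $b$ gives a junction realizing the three patterns with exactly one value 1.

**Networks.** Fix a type. Its $O(m)$ class and rotor toggles are *sources* if their default value is 0, and *sinks* otherwise. The rotors supply both kinds.

There is an acyclic digraph with $O(mL)$ nodes in which the sources and sinks have degree one, every other node has degree three and indegree one or two, and any $j$ sources can be joined to any $j$ sinks by disjoint directed paths. To obtain it, attach the sources and sinks to a Beneš network [2], delete everything that is on no source–sink path, split the nodes of degree four, and suppress those of degree two.

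Replace the inner nodes by junctions and the arcs by wires, reading the head of an arc as the toggle of value 1. Any reorientation that preserves the inner indegrees can then be realized by a coloring. If equally many sources and sinks change value, we reverse disjoint paths between them. So the network accommodates every setting with the default total value.

We distribute the third colors of the junctions of each type evenly. Each pair of colors then occurs in $O(mL)$ rotors and junctions.

**Placing rotors and junctions.** We place these one at a time. Ports and slots of placed gadgets are *reserved*; each color has $O(smL)$ reserved slots.

For a gadget with colors $a,b,c$, choose a uniformly random positive vertex of $V_a\cap V_b\cap V_c$. For a junction, also choose two uniformly random neighbors of it in this set. The positive side has at least $\gamma|V(H)|/2$ vertices, so any given vertex is chosen with probability $O(\gamma^{-8}/|V(H)|)$.

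With probability $1-o(1)$, the chosen vertices are distinct, their required slots are unreserved, and the chosen edges are unused edges of $Q$. We condition on this event. For a fixed pair of colors and a fixed neighborhood, the conditional expected numbers of gadget vertices sum to $O(k\rho L\gamma^{-11}/s)$. By the Chernoff bound we can therefore ensure:

> (∗) For each type $\{a,b\}$, every neighborhood has at most $\varepsilon^3k/s$ vertices that carry a class toggle of this type or lie in a rotor or junction using both $a$ and $b$.

**Finding the wires.** For each type, remove from $H[U\cap V_a\cap V_b]$ the vertices with a reserved slot of color $a$ or $b$. Also discard all edges outside $Q$ and all edges of junctions. By (∗), each vertex loses weight at most $\varepsilon$. By Claim 4, the weighted random walk on the remaining graph has spectral gap $\Omega(\gamma)$.

From each end of a required wire, take a weighted random step into this graph. Continue for $\gamma^{-2}$ or $\gamma^{-2}+1$ steps, so that both walks finish on the same side. Both final distributions are within $o(1)$ of the stationary distribution on that side. Couple the walks so that they finish at the same vertex with probability at least $1/2$. In that event they contain a path for the wire. Its *resources* are its edges and the $a$- and $b$-slots of its inner vertices, $O(\gamma^{-2})$ in all.

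Each step uses a given edge with probability $O(1/(\varepsilon\gamma^2k))$. By (∗), the walks of one type make $O(\varepsilon^2/(\gamma^2s))$ expected visits to any vertex at their first step. The same bound holds at every later step, since the stationary distribution is nearly uniform. Summing over steps and types, each slot is used $O(\varepsilon^2\gamma^{-4})=O(\gamma^6)$ times in expectation. Each edge is used $O(s^2/(\varepsilon\gamma^2k))=O(\gamma^6)$ times.

Hence $\Omega(j\gamma^{-6})$ resources are needed to meet all possible paths of any $j$ wires. Theorem 6 gives paths with pairwise disjoint resources for all the wires.

**Completion.** For each color $c$, consider the vertices of $V_c$ whose $c$-slot is neither reserved nor used by a wire. They form a set with equal sides. Indeed, in the default setting the other $c$-slots are covered in pairs, by edges of $F_0$, wires and junctions. An edge of $F_0$ that also lies in a wire or junction is counted in both roles.

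Pass from $H[V_c]$ to this set and to the unused edges of $Q$. Each vertex loses weight at most
$$\frac{2\varepsilon k/\gamma+\varepsilon^3k+2s}{\gamma^2k}=O(\gamma^2).$$
So Claim 4 gives a perfect matching. We choose these matchings one color after another.

Let $A$ consist of the wires, the junction edges and these matchings. Counting slots in the default setting gives the degree identity. Given $F\subseteq Q-A$, we color $F$ through the ports, turn the rotors, and reorient the networks. This covers every slot exactly once. ∎

### 5.5 Equivalence

Suppose a certificate exists. Start from (b) and apply Claim 5 to each hub in turn. This gives subgraphs $F_h\subseteq Q_h$ with degrees $f_h$, and a $(k-s)$-edge-coloring of $G-(A\cup\bigcup F_h)$. By (a), another $s$ colors finish the coloring.

Conversely, let $\varphi$ be a $k$-edge-coloring of $G$. By random sampling, choose disjoint groups $C_1,\dots,C_s$ of $g$ colors so that, for all $h$, each $v\in V(H_h)$ has $(1\pm\varepsilon)gp_h(v)$ edges of $H_h$ in each group. Fix $c_i\in C_i$.

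For a set $S\subseteq\bigcup E(H_h)$, cut every edge $uv$ of each $H_h-S$ into stubs with labels $\sigma_h(u)e_h$ and $\sigma_h(v)e_h$. Then $\varphi$ becomes a balanced coloring. Apply Lemma 7 independently to each group. Let $V_i^h$ be the set of vertices with a stub of hub $h$ colored $c_i$.

To use Claim 6, we need $S$ to contain every edge that lies inside too few of these sets. But the sets themselves depend on $S$. We resolve this by a fixed point.

Let $\mathcal X$ be the polytope of vectors $x\in[0,1]^{\bigcup E(H_h)}$ whose sum at each vertex, within each $H_h$, is at most $8/\gamma^2$. Given $x\in\mathcal X$, put each edge $e$ into $S$ independently with probability $x_e$. For $uv\in H_h$, define
$$q_{uv}(x)=\frac1s\sum_{i=1}^s\Pr[u,v\in V_i^h].$$
This is a polynomial in $x$.

W.h.p. $S$ has maximum degree at most $16/\gamma^2$ in each $H_h$. Given such an $S$, the sets $V_i^h$ have marginals $(1\pm2\varepsilon)p_h$. Average the covariance bound of Lemma 7 over $S$ and $i$. This gives $q_{uv}(x)\ge\gamma^2/2-\kappa_{uv}$, where $\kappa_{uv}\ge0$ and $\sum_v\kappa_{uv}\le2$ within each $H_h$. So at most $8/\gamma^2$ edges of $H_h$ at any vertex have $q_e(x)<\gamma^2/4$.

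It follows that the continuous map
$$x\longmapsto\Big(\min\big\{1,\max\{0,\ 2-8q_e(x)/\gamma^2\}\big\}\Big)_e$$
sends $\mathcal X$ to itself. By Brouwer's theorem it has a fixed point $x$. At this point, every edge with $x_e<1$ has $q_e(x)>\gamma^2/8$.

Run the experiment with this $x$. The set $V_i^h$ depends only on $S\cap\varphi^{-1}(C_i)$ and on the random choices for group $i$. Hence $V_1^h,\dots,V_s^h$ are independent, both unconditionally and given $S$. By the Chernoff bound, w.h.p. every edge of $H_h-S$ lies inside at least $\gamma^2s/16$ of them. Applying Claim 6 conditionally on $S$, we obtain w.h.p. sets $A_h\subseteq H_h-S$ and functions $f_h$ for all $h$.

Let $A$ consist of all the $A_h$ and all uncut edges that now have one of the colors $c_1,\dots,c_s$. Both $A$ and $S$ have maximum degree at most $s$. Claim 6 gives (a). By its degree identity, deleting the items of colors $c_1,\dots,c_s$ leaves exactly the stub graph in (b), with a balanced coloring. This proves Lemma 10.

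### 5.6 Proof of Theorem 1

Reject if the maximum degree exceeds $k$. Accept if $k\ge n$, by Vizing's theorem. If $k<s^3+g$, there are $\tilde O(n)$ edges, and we try all colorings. Otherwise, guess and delete $k\bmod g$ color classes, which reduces to the setting of this section.

Compute $H_1,\dots,H_N$ and enumerate the $2^{\tilde O(n)}$ possible certificates. Condition (a) concerns only graphs with $\tilde O(n)$ edges, so exhaustive search checks it in time $2^{\tilde O(n)}$. In condition (b), every subgraph has average degree at most $k/L^3+s\le2(k-s)/L^3$, and $Nk=\tilde O(n)$. So Lemma 9 checks it in time $2^{\tilde O(n)}$. The answer is correct by Lemma 10, and all enumerations use polynomial space.

To construct a coloring, try the $2^{O(n\log n)}$ matchings $M$ until $G-M$ is $(k-1)$-edge-colorable, and repeat. ∎

## 6 Conclusions and further research

Under ETH, the exponent in the complexity of edge coloring is nearly linear in $n$ without lists and quadratic with them. We have not obtained a $2^{O(n)}$-time algorithm, or even a $2^{O(n\log n)}$-time one, and both questions remain open. Our power of $\log n$ is in the thousands and has not been optimized. Removing it would need a new idea for graphs of polylogarithmic degree, where we use brute force. It would also be interesting to handle multigraphs, since our bound on the number of hubs relies on the graph being simple.
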